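\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\G{\Gamma}
\def\e{\varepsilon}
\def\HH{\mathcal H}
\def\NN{\mathcal N}
\def\GG{\mathcal G}
\def\UU{\mathcal U}
\def\TT{\mathcal T}
\def\U{{\rm U}}
\def\EU{{\rm EU}}
\def\St{{\rm St}}
\def\StU{{\rm StU}}
\def\Sp{{\rm Sp}}

\begin{document}

\title{Schur multipliers, Grothendieck pairs and projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth complex projective surfaces $X$ and $Y$ whose fundamental groups are residually finite and not isomorphic, together with an embedding $\pi_1X\hookrightarrow\pi_1Y$ that induces an isomorphism of profinite completions.

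We also construct infinitely many smooth projective surfaces with the same algebraic fundamental group whose topological fundamental groups are residually finite and pairwise non-isomorphic.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{Grothendieck pair} is an embedding $u:P\hookrightarrow\G$ of residually finite groups that is not onto, but that induces an isomorphism $\hat u:\hat P\to\hat\G$ of profinite completions. Grothendieck \cite{groth} asked whether $P$ and $\G$ can both be finitely presented. Platonov and Tavgen \cite{PT} found finitely generated pairs, and Bridson and Grunewald \cite{BG} found finitely presented ones.

These examples leave open the case that prompted the question. A group is \emph{projective} if it is the fundamental group of a smooth complex projective variety. Its profinite completion is then the algebraic fundamental group of the variety, and one wants to know how much is lost in passing from the one to the other. The Rips construction, on which \cite{BG} rests, offers no way of making the groups projective. In the positive direction, Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite{HLPSV} show that several families of K\"ahler groups, including products of surface groups, contain no K\"ahler subgroup with which they form a Grothendieck pair. Our main result is that such pairs nevertheless exist.

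\begin{thmA}\label{t:pair}
\begin{enumerate}
\item There is a residually finite projective group $\G$ with an injective, non-surjective endomorphism that induces an automorphism of $\hat\G$.
\item There are smooth projective surfaces $X,Y$ with residually finite fundamental groups, and an embedding $u:\pi_1X\hookrightarrow\pi_1Y$, such that $\hat u$ is an isomorphism and $\pi_1X\not\cong\pi_1Y$.
\end{enumerate}
\end{thmA}

As in Grothendieck's question, $u$ is a homomorphism of groups; we do not claim that it comes from a morphism $X\to Y$. The difficulty lies in securing residual finiteness, since a projective group can fail to embed in its profinite completion \cite{toledo} and can even be infinite with trivial completion \cite{HW}.

One may also ask how many projective groups can share a profinite completion. Galois conjugation, following Serre \cite{serre}, produces arbitrarily large finite families, and the authors of \cite{HLPSV} ask whether a family of residually finite K\"ahler groups with a common completion can be infinite.

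\begin{thmA}\label{t:genus}
There is an infinite tower of finite \'etale covers $\cdots\to W_2\to W_1\to W_0$ of smooth projective surfaces such that the groups $\pi_1W_j$ are residually finite and pairwise non-isomorphic, while their profinite completions are all isomorphic.
\end{thmA}

Our starting point is Bridson's observation \cite{bridson} that, for an extension $1\to N\to G\to Q\to 1$, the Schur multiplier $H_2(Q;\Z)$ can prevent $\hat N\to\hat G$ from being injective. There this is an obstacle to building Grothendieck pairs. Here it is what produces them. We construct a residually finite projective group $\Lambda$ with a central element $t$ of infinite order, coming from a Schur multiplier, whose order in every finite quotient is a power of $3$. Theorem \ref{t:genus} follows quickly. Moreover $1+t$ is not a unit of $\mathbb F_3\Lambda$, although it acts invertibly on every finite module. We build a projective group containing a Heisenberg group over $\mathbb F_3\Lambda$, and multiplication by $1+t$ gives the endomorphism in Theorem \ref{t:pair}.

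Several ingredients have precedents. Killing powers of vanishing cycles is an idea of Bogomolov and Katzarkov \cite{BK}. Central extensions were realised on linear sections of joins by Campana \cite{campana} and by Carlson and Toledo \cite{CT}. Proposition \ref{p:braid} is an analogue, for braids on a torus, of Assion's presentations of finite symplectic groups \cite{assion}.

\section{A criterion for projectivity}

Subgroups of finite index in projective groups are projective, and by the Lefschetz theorem every projective group is the fundamental group of a surface. The two lemmas below are versions of standard devices of Serre and Koll\'ar; cf.~\cite{ABCKT}.

\begin{lemma}\label{l:serre}
Let $X$ be a smooth projective variety, and let $\G$ contain $\pi_1X$ as a normal subgroup of finite index. If the action of $\pi_1X$ on the universal cover extends to a holomorphic action of $\G$, then $\G$ is projective. In particular, a residually finite group that maps onto a projective group with finite kernel is projective.
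\end{lemma}

\begin{proof}
The finite group $\Phi=\G/\pi_1X$ acts freely on some simply connected smooth projective variety $X'$, and $\G=\pi_1((X\times X')/\Phi)$.
\end{proof}

Let $U$ be a smooth quasi-projective variety. Consider a holomorphic map from a punctured disc to $U$ that extends over the puncture as a map to a projective compactification. We call the image of a positively oriented circle about the puncture a \emph{small loop}.

\begin{lemma}\label{l:small}
Let $\rho:\pi_1U\to\G$ be an epimorphism, with $\G$ residually finite. If every small loop has image of finite order, and $\ker\rho$ is normally generated by small loops, then $\G$ is projective.
\end{lemma}

\begin{proof}
Compactify $U$ by a normal crossing divisor. The local fundamental groups at boundary points fall into finitely many conjugacy classes. They are finitely generated abelian groups generated by small loops, so their images in $\G$ are finite. Choose a normal subgroup $\G'$ of finite index that meets these images trivially. Let $U'\to U$ be the corresponding cover, and let $X$ be a smooth projective compactification of $U'$ to which the action of $\G/\G'$ extends. The small loops of $U'$ are precisely the lifts of the small loops in $\ker\rho$, and they normally generate the kernel of $\pi_1U'\to\pi_1X$. So $\pi_1X=\G'$, and Lemma \ref{l:serre} applies.
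\end{proof}

\section{Pushing a pair of branch points}\label{s:push}

Throughout, $k=\mathbb F_3$. Let $Q$ be a group and let $R=kQ$, with the involution $\bar g=g^{-1}$. We write $\pm Q$ for $\{\pm1\}\times Q\subset R^\times$.

Let $C$ be a closed oriented surface of positive genus and $\lambda:\pi_1C\to Q$ an epimorphism. Let $B\subset C$ be a non-empty finite set of even cardinality, and let $\e:\pi_1(C\smallsetminus B)\to\{\pm1\}$ take the value $-1$ on the meridians. Then $\e\lambda$ defines a branched cover $\hat C\to C$ with group $\pm Q$. Let $M=M(B)$ be the subspace of $H_1(\hat C;k)$ on which the deck transformation $-1$ acts as $-1$. This is a left $R$-module with the skew-hermitian form $\<v,w\>=\sum_{g\in Q}(v\cdot gw)g$. Its isometry group is denoted $\U(M)$.

Give $C$ a cell structure with vertex set $B$, a single $2$-cell, and a vertex of valence one. The $(-1)$-eigenspace of the chain complex of $\hat C$ is then a split injection $R\to R^m$ in degrees $2$ and $1$. So $M$ is free, and by Poincar\'e duality its form is non-singular.

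A \emph{$j$-disc} is an embedded closed disc containing exactly $j$ points of $B$, all in its interior. An \emph{arc} is an embedded arc that meets $B$ in its two endpoints. Braids in a disc, and powers of Dehn twists, are lifted to $\hat C$ so as to be the identity off the preimage of their support. We use the following standard facts.

\begin{itemize}
\item[(a)] An arc $\alpha$ lifts to a closed curve, with class $v\in M$, and the half-twist $\sigma_\alpha$ acts by $u\mapsto u+\<u,v\>v$. Hence the braid group of any disc has finite image in $\U(M)$.
\item[(b)] If $D$ is a $j$-disc with $j$ odd, then the homology $V_D$ of a component of its preimage is a symplectic $k$-space of dimension $j-1$. The braid group of $D$ induces all of $\Sp(V_D)$ \cite{acampo}. Also $M=(R\otimes V_D)\perp M(B')$, where $B'$ is obtained by collapsing $D$ to a point.
\item[(c)] Let $\delta\subset C\smallsetminus B$ be a simple closed curve with $\lambda(\delta)=1$. Put $o(\delta)=2$ if $\e(\delta)=-1$, and $o(\delta)=3$ otherwise. Then $T_\delta^{o(\delta)}$ acts trivially on $M$. (It lifts to a product of twists in curves invariant under $-1$, or to a product of cubes of twists.)
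\end{itemize}

Now add two branch points, joined by an arc $\alpha$ in a small disc $D_\alpha$ disjoint from $B$, and leave $\e$ unchanged outside $D_\alpha$. The new module is $M^+=(Re\oplus Rf)\perp M$, where $e,f$ is a hyperbolic pair and $e$ is the class of $\alpha$. For $v\in M$ and $b\in R$ with $b-\bar b=\<v,v\>$ there is an isometry
$$
E(v,b)=E_e(v,b):\ u\mapsto u+\<u,v\>e+\<u,e\>(v+be).
$$
One has $E(v,b)E(v',b')=E(v+v',b+b'+\<v',v\>)$, so these isometries form a group $\HH=\HH(e)$ of exponent $3$, in which
\begin{equation}\label{e:comm}
[E(v,b),E(v',b')]=E\big(0,-\<v,v'\>-\overline{\<v,v'\>}\big).
\end{equation}
Thus $[\HH,\HH]=\{E(0,b):b=\bar b\}$ and $\HH^{ab}=M$. The half-twist $\sigma_\alpha$ acts as $\tau=E(0,1)$.

For $g\in\pm Q$, let $h(g)$ be the isometry that fixes $M$ and sends $e,f$ to $g^{-1}e,g^{-1}f$. It conjugates $E(v,b)$ to $E(gv,gb\bar g)$. Put
$$
\tilde G=\HH\rtimes h(\pm Q),\qquad G=\tilde G/\<\tau\>.
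$$

Given a framed loop $\gamma$ in $C\smallsetminus B$, drag $D_\alpha$ around $\gamma^{-1}$. We call the resulting homeomorphism a \emph{push} of $\alpha$. Lifting the isotopy to $\hat C$ determines an action of the push on $M^+$. This action multiplies $e$ by $\e\lambda(\gamma)^{-1}$ and is trivial on $e^\perp/Re=M$, so it lies in $\tilde G$. A change of framing alters the push by a power of $\sigma_\alpha^2$. We therefore obtain a homomorphism
$$
\psi:\pi_1(C\smallsetminus B)\to G
$$
that lifts $\e\lambda$.

Suppose that $\e\lambda(\gamma)=1$, and let $[\gamma]$ be the component in $M$ of the class of the lifted loop. The push adds to a cycle one translate of $e$ for each intersection with a $\pm Q$-translate of that loop. Hence
\begin{equation}\label{e:push}
\psi(\gamma)=E(\pm2[\gamma],*).
\end{equation}

\begin{prop}\label{p:heis}
Suppose that $|B|\ge8$. Let $\mathcal V$ be a set of simple closed curves in $C\smallsetminus B$, on which $\lambda$ is trivial, that includes the boundaries of all $j$-discs with $1\le j\le 3$. Suppose that $\ker\lambda$ has a set of normal generators, each of which is represented by members of $\mathcal V$ with both values of $\e$. Then $\psi$ is onto, and its kernel is normally generated by $\{\delta^{o(\delta)}:\delta\in\mathcal V\}$.
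\end{prop}

\begin{proof}
Surjectivity follows from \eqref{e:push}, because $\HH$ is nilpotent. The push along a simple curve $\delta$ is the product of opposite twists in two curves parallel to $\delta$, so $\psi(\delta^{o(\delta)})=1$ by (c).

Let $\pi$ be the quotient of $\pi_1(C\smallsetminus B,*)$ by those relators that come from discs. We call the conjugates of meridians in $\pi$ \emph{reflections}. The even products of reflections form the kernel $\NN$ of $\pi\to\pi_1C\times\{\pm1\}$.

A disc is \emph{based} if $*$ lies on its boundary. The standard generators of a based disc satisfy $r_i^2=(r_ir_j)^3=(r_ir_jr_l)^2=1$. So the even words in them form an elementary abelian $3$-group that is inverted by every $r_i$. For a based $j$-disc $D$ with $j$ odd, \eqref{e:push} identifies this group with $V_D$.

\smallskip
\emph{Step 1.} Let $D$ be a based $3$-disc with boundary $s$, and let $F\subset\pi$ be the subgroup carried by the exterior of $D$. We claim that every reflection represented by a lasso in the exterior inverts $V_D$.

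If the tail $\gamma:[0,1]\to C$ of the lasso is embedded, then it lies with $D$ in a based $4$-disc, and the claim holds. Otherwise put $\gamma$ in general position and take the double point $\gamma(a)=\gamma(b)$, $a<b$, with $b$ maximal. Let $\gamma'$ be obtained by sliding the strand at $a$ along $\gamma[b,1]$ and over its end, and let $\gamma''=\gamma[0,a]\gamma[b,1]$. Both paths have fewer double points than $\gamma$, and the reflection of $\gamma$ is the conjugate of that of $\gamma'$ by that of $\gamma''$. The claim follows by induction.

If $r$ is an embedded exterior lasso, then $s^2=(sr)^3=1$, so $s$ is conjugate to $r$ in $F$. Thus $\NN'=\NN\cap F$ consists of even products of exterior lassos, and it centralises $V_D$. Let $\NN''$ be generated by the $F$-conjugates of $V_D$. Since $\pi=\<F,V_D\>$, the subgroup $\NN''$ is normal and $\pi=\NN''F$. Therefore
\begin{equation}\label{e:split}
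\NN=\NN'\NN''\quad\text{and}\quad[\NN',\NN'']=1.
\end{equation}

\emph{Step 2.} Let $D^+\supset D$ be a based $7$-disc, let $V=V_{D^+}$, and let $F^+\subset F$ be carried by the exterior of $D^+$. Fix $g,h\in F^+$, and for $v,w\in V$ put $c(v,w)=[gvg^{-1},hwh^{-1}]$.

The orthogonal complement $V_D^\perp\subset V$ lies in $\NN'$, so $c(v,w)=1$ for $v\in V_D$ and $w\in V_D^\perp$. The braid group of $D^+$ acts on $\pi$ and fixes $F^+$. By (b), then, $c(v,w)=1$ for every linearly independent orthogonal pair. The same holds if $w\in kv$ with $v\ne0$, since $w$ is then a difference of two vectors in $v^\perp\smallsetminus kv$.

It follows that $c(v,w)$ is unchanged if we add an element of $v^\perp$ to $w$, or an element of $w^\perp$ to $v$. Such moves connect any two pairs with the same non-zero product. So $c(v,w)$ depends only on $v\cdot w$.

Evaluating $c$ on $V_D$ and on $V_D^\perp$, we see that its values lie in $\NN'\cap\NN''$, which is central in $\NN$. Moreover $\NN''$ is generated by the $F^+$-conjugates of $V_D$, because $F^+$ maps onto $\pi_1C$ and the exterior lassos normalise $V_D$. By \eqref{e:split}, therefore, $V_D$ lies in the second centre of $\NN$, and $[V_D,\NN]$ is generated by elements $c(v,w)$ for various $g,h$. This applies to every based $3$-disc in $D^+$, so the same is true with $V$ in place of $V_D$.

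\smallskip
\emph{Step 3.} Fix $D$, and let $D^+$ vary over the based $7$-discs containing it. The groups $V_{D^+}$ normally generate $\NN$. Indeed, modulo these groups all embedded exterior lassos equal $s$, hence so do all exterior lassos by the induction in Step 1, hence so do all reflections. Thus $\NN$ is nilpotent of class at most $2$.

Now impose the remaining relators, and let $N$ be the image of $\NN$. By the hypothesis on $\ker\lambda$, the quotient by $N$ is $\pm Q$. The group $N^{ab}$ has exponent $3$ and is inverted by reflections, so it is a quotient of $M$. By \eqref{e:push}, $\psi$ induces an isomorphism $N^{ab}\to M$. It remains to show that $\psi$ is injective on $[N,N]$.

Regard the commutator as a bi-additive map on $N^{ab}$. By Step 2 there are elements $z(g,h)$, for $g,h\in Q$, such that
$$
[gv,hw]=z(g,h)^{v\cdot w}\qquad(v,w\in V_{D^+}).
$$
They do not depend on $D^+$, since they can be computed in $V_D$. They generate a normal subgroup modulo which each $V_{D^+}$ is central in $N$, so they generate $[N,N]$.

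Take a $3$-disc $D'$ disjoint from $D$, and join it to $*$ by an embedded path, so that it lies in some $D^+$. Dragging $D'$ and its path around a loop in the exterior of $D$ gives another such configuration. This multiplies the image of $V_{D'}$ in $N^{ab}$ by $\pm a$, where $a\in Q$ can be prescribed. Hence $z(ga,ha)=z(g,h)$, and we may write $z(g,h)=z(gh^{-1})$.

Skew-symmetry gives $z(g)=z(g^{-1})$. Also $z(g)^3=1$, and $z(1)=1$ because $V_D$ is abelian. By \eqref{e:comm}, $\psi(z(g))=E(0,-g-g^{-1})$. The elements $g+g^{-1}$, indexed by the sets $\{g,g^{-1}\}$ with $g\ne1$, are linearly independent in $R/k$. So $\psi$ is injective on $[N,N]$.
\end{proof}

\section{A Schur multiplier that is visible only at $3$}\label{s:schur}

In this section and the next, $C$ is an elliptic curve, $Q=\pi_1C$ and $R=k[x^{\pm1},y^{\pm1}]$. The set $B$ consists of $n=3l$ points lying in disjoint $3$-discs $D_1,\dots,D_l$, where $l$ is even and large. By (b),
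$$
M=H_1\perp\dots\perp H_l\perp M_0,
$$
where $H_i$ has a hyperbolic basis $e_i,e_{-i}$ given by arcs $\alpha_i,\alpha_{-i}\subset D_i$. The module $M_0$ is free of rank $l$ and has Witt index at least $\lfloor l/3\rfloor$. We write $D_{-i}=D_i$, and $h_i(g)$ for the isometry $h(g)$ attached to $H_i$.

The \emph{root groups} are
$$
X_i=\{E_{e_i}(v,b):v\in M_0\},\qquad X_{ij}=X_{ji}=\{E_{e_i}(ae_j,0):a\in R\},
$$
where $j\ne\pm i$. They generate the perfect group $\EU=\EU(M)$. The Steinberg group $\StU$ of Petrov \cite{petrov} is the free product of the root groups modulo the usual commutator formulas, for all pairs other than $(X_i,X_{-i})$ and $(X_{ij},X_{-i,-j})$. We quote two theorems.

\begin{itemize}
\item (Voronetsky \cite{vor}) For $l\ge4$, the map $\StU\to\U(M)$ has central kernel and normal image. This holds over any finitely generated commutative $k$-algebra with involution.
\item (Friedrich \cite[Theorem B and \S3]{fried}) Let $A$ be a skew-hermitian $R$-module of sufficiently large Witt index. The graph of hyperbolic pairs in $A$, with orthogonal pairs adjacent, is connected. Adding a hyperbolic plane to $A$ induces an isomorphism on $H_2([\U(A),\U(A)];\Z)$.
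\end{itemize}

\begin{lemma}\label{l:H2}
$H_2(\EU;\Z)\cong\Z$.
\end{lemma}

\begin{proof}
First we show that $\EU=[\U(M),\U(M)]$. Two orthogonal hyperbolic pairs $(e,f),(e',f')$ determine a \emph{swap}, which sends them to $(e',f'),(-e,-f)$ and fixes their orthogonal complement. By connectivity, all swaps are conjugate in $\U(M)$. One of them is a product of three root elements, so all of them lie in $\EU$. Repeated use of connectivity now gives $\U(M)=\EU\cdot\U(A)$ for every orthogonal summand $A\cong M_0$ with hyperbolic complement. Since $M_0\perp(-M_0)$ is hyperbolic, $M\cong M_0\perp M_0\perp(-M_0)$ has two mutually orthogonal summands of this kind. Their isometry groups commute, so $\U(M)/\EU$ is abelian.

By stability, $H_2(\EU;\Z)$ is therefore the skew-hermitian $K$-group $GW_2^-(R)$. As $2$ is invertible, there is a natural fibre sequence of spectra $K_{hC_2}\to GW^-\to L^-$ \cite[Theorem 7.6]{schl}. The assembly map $B\Z^2_+\wedge F(k)\to F(R)$ is an equivalence for $F=K$ \cite{quillen} and for $F=L^-$ \cite{ranicki}; decorations are immaterial because the relevant Whitehead and projective class groups vanish. So it is an equivalence for $F=GW^-$, and
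$$
GW_2^-(R)\cong GW_2^-(k)\oplus GW_1^-(k)^2\oplus GW_0^-(k).
$$
The first two terms vanish because the stable symplectic group over $k$ is super-perfect. The last is $\Z$.
\end{proof}

Let $1\to K\to\St\to\EU\to1$ be the universal central extension, so that $K\cong\Z$. The elements $d_1=h_1(x)^{-1}h_2(x)$ and $d_2=h_1(y)^{-1}h_3(y)$ lie in $\EU$ and commute. Let $\kappa\in K$ be the commutator of their lifts.

\begin{lemma}\label{l:St}
\begin{enumerate}
\item $\kappa\ne1$, and $\St$ is residually finite.
\item The image of $K$ in every finite quotient of $\St$ is a $3$-group.
\item Every subgroup of finite index in $\EU$ is absolutely irreducible over the fraction field of $R$, and its centraliser in $\EU$ lies in $\{\pm1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\EU\subset{\rm SL}_n(R)$ is residually finite and $K$ is cyclic. So it suffices to find finite quotients of $\St$ in which $\kappa$ has arbitrarily large order. We use the Toeplitz description of the Contou-Carr\`ere symbol.

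Let $A=k[\eta]/(\eta^m)$. Let $S$ and $S^*$ be the forward and backward shifts on $\bigoplus_{i\ge0}A$, so that $S^*S=1$ and $P=1-SS^*$ is the projection to the first summand. The $A$-algebra $\mathcal A$ that they generate contains the finite matrices as an ideal, with quotient $A[s^{\pm1}]$. The images of the units $\tilde x=1-\eta S^*$ and $\tilde y=1-\eta S$ generate a finite local subring $A_0$ of this quotient. Sending $x,y$ to these images defines a map $R\to A_0$.

The group ${\rm SL}_n(A_0)$ is generated by elementary matrices, so its preimage in ${\rm GL}_n(\mathcal A)$ maps onto it. The kernel consists of finite perturbations of the identity, on which the determinant is defined and invariant under conjugation. Dividing by those of determinant $1$, we get a central extension of ${\rm SL}_n(A_0)$ by $A^\times$. By universality $\St$ maps to this finite group, and $\kappa$ goes to the square of
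$$
\det[\tilde x,\tilde y]=\det(1+\eta^2P\tilde x^{-1}\tilde y^{-1})=(1-\eta^2)^{-1}.
$$
The order of this element tends to infinity with $m$.

(2) Let $J$ be a normal subgroup of finite index in $\St$, and let $J'$ be the kernel of $\StU\to\St/JK$. Let $I$ be the set of $a\in R$ such that the element of $X_{ij}$ with parameter $a$ lies in $J'$ for all $i,j$. The commutator formulas show that $I=\bar I$ is an ideal of finite index, and that $J'$ contains every root element that is trivial modulo $I$. Thus $\St/JK$ is a quotient of the Steinberg group over $R/I$, which is a central extension of $\Phi=\EU(M/IM)$.

The kernel of $\St\to\Phi$ therefore maps into the second centre of the perfect group $\St/J$, and hence into its centre. So $\St/J$ is a quotient of the universal central extension of $\Phi$, and it is enough to check that $H_2(\Phi;\Z)$ is a $3$-group. Reduction modulo the radical of $I$ expresses $\Phi$ as an extension, with kernel a $3$-group, of a product of groups $\Sp_n$, ${\rm SU}_n$ and ${\rm SL}_n$ over finite fields. These are super-perfect because $n$ is large.

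(3) Such a subgroup meets every root group in a subgroup of finite index, which forces absolute irreducibility. The only scalars in ${\rm SL}_n(R)$ are $\pm1$.
\end{proof}

\section{The proof of Theorem \ref{t:genus}}

Let $\mathcal L$ be the square root of $\mathcal O_C(B)$ that corresponds to $\e$. Put $V=H^0(C,\mathcal L^2)\cong\C^n$, and let $U\subset V$ be the set of sections with simple zeros. The double covers $w^2=s$, for $s\in U$, give a monodromy representation $\rho:\pi_1U\to\U(M)$. The class $q$ of a $\C^*$-orbit is central, and $\rho(q)=-1$.

Since $U/\C^*$ is a fibre of the sum map from the configuration space to $C$, the group $\pi_1U/\<q\>$ is the kernel of the map ${\rm Br}_n(C)\to H_1(C;\Z)$ on the braid group. Each half-twist lifts to a meridian of the discriminant $V\smallsetminus U$. This lift is unique because $q$ has non-zero linking number with the discriminant. For the same reason, the braid group of any disc lifts to $\pi_1U$. Let $\sigma\in\pi_1U$ be a half-twist and $T\in\pi_1U$ the full twist of a $5$-disc. Both are well defined up to conjugacy.

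\begin{prop}\label{p:braid}
The representation $\rho$ lifts to an isomorphism $\pi_1U/\<\!\<\sigma^3,T^2\>\!\>\to\St$. It sends $q^2$ to a non-trivial element of $K$.
\end{prop}

\begin{proof}
Call the quotient $\tilde\GG$. It is perfect, because it is generated by conjugates of $\sigma$, and $T^2$ is a product of $40$ of them. By Coxeter \cite{coxeter}, the $5$-strand braid group modulo cubes of half-twists is $\Z/3\times\Sp_4(k)$. The element $T^2$ is trivial in the second factor, by (c), and non-trivial in the first. So in $\tilde\GG$ the braid group of a $5$-disc becomes $\Sp_4(k)$, and $\rho$ is injective on it.

Pushes need not lie in $\pi_1U$, so we use a larger group. Consider the pairs consisting of a braid that preserves $\e$ and a lift of it to the double cover. They form a group acting on $M$. Let $\GG$ be its quotient by the conjugates of $\sigma^3$ and $T^2$. The kernel of $\GG\to H_1(C;\Z)$ is $\GG_0=\tilde\GG/\<q^2\>$.

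\smallskip
\emph{Step 1: the pushes.} We apply Proposition \ref{p:heis} to the pushes of $\alpha_i$, with $B\smallsetminus\partial\alpha_i$ in place of $B$. Here $\lambda$ is an isomorphism, so only the relators coming from discs are needed. Up to conjugacy, the push along such a relator is supported in a $5$-disc, so in $\GG$ it equals a power of $\sigma_{\alpha_i}$. Hence $\rho$ is injective on the group of pushes of $\alpha_i$ in $\GG$. In particular, the subgroup $\UU_i\subset\GG_0$ of pushes along loops with $\e\lambda=1$ maps isomorphically to $\HH(e_i)$. Any braid supported away from $\alpha_i$ normalises $\UU_i$.

\smallskip
\emph{Step 2: the Steinberg relations.} Lift $X_i$ and the $X_{ij}$ to $\UU_i$. By \eqref{e:push}, the pushes in $\UU_i$ that avoid all the discs $D_m$ with $m\neq\pm i$ map onto $X_i$. So the lift of $X_i$ is supported away from those discs.

The push of $\alpha_i$ once around $\alpha_j$, along an embedded path that avoids the other discs, is also a push of $\alpha_j$ around $\alpha_i$. With suitable framing it acts as $E_{e_i}(ge_j,0)$ for some $g\in\pm Q$. We obtain all $g\in \pm Q$ by conjugating with pushes of $\alpha_i$ that avoid every $D_m$ with $m\ne\pm i$. So the lifts of $X_{ij}$ to $\UU_i$ and to $\UU_j$ agree, and they are supported away from $D_m$ for $m\ne\pm i,\pm j$.

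Each commutator formula of $\StU$ can be written as $\zeta\xi\zeta^{-1}=\xi_1\cdots\xi_r$, where $\xi$ and the $\xi_s$ lie in root groups that share an index $i$, and the root group of $\zeta$ does not have the index $-i$. The lift of $\zeta$ normalises $\UU_i$. So the lifts of the two sides lie in $\UU_i$ and have the same image under $\rho$, and hence are equal. We obtain a homomorphism $\StU\to\GG_0$, whose image $\mathcal S$ is generated by the $\UU_i$.

\smallskip
\emph{Step 3: $\mathcal S=\GG_0$.} If an arc $\beta$ misses $D_i$, then $\beta\cup D_i$ lies in a $5$-disc. In the corresponding copy of $\Sp_4(k)$, the groups $\UU_i$ and $\UU_{-i}$ contain the unipotent radicals of two opposite parabolic subgroups. These generate $\Sp_4(k)$, so $\sigma_\beta\in\mathcal S$.

Let $P_i\subset{\rm Br}_n(C)$ consist of the braids supported away from $D_i$. The kernel $P_i^0$ of $P_i\to H_1(C;\Z)$ is generated by half-twists that miss $D_i$. Since $P_j=P_j^0(P_i\cap P_j)$ for all $i,j$, each $P_j$ normalises $\<P_1^0,\dots,P_l^0\>$. The $P_j$ generate ${\rm Br}_n(C)$, so this subgroup is normal and contains all half-twists. Thus $\mathcal S\<q\>=\GG_0$. As $\GG_0$ is perfect, $\mathcal S=\GG_0$.

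\smallskip
\emph{Step 4: the centre.} By Voronetsky's theorem, $\GG_0$ is a central extension of $\EU$. Hence so is the perfect group $\tilde\GG$.

The extension $\St\to\EU$ splits over every finite perfect subgroup, because $K\cong\Z$. So the image under $\rho$ of a meridian has a unique lift of finite order. By the Zariski--van Kampen theorem, $\pi_1U$ has a presentation whose generators are meridians and whose relations have the form $\mu=w\mu'w^{-1}$. The lifts of finite order therefore define a homomorphism $\pi_1U\to\St$. It kills $\sigma^3$ and $T^2$, because the braid group of a $5$-disc is sent to a lifted copy of $\Sp_4(k)$. A perfect central extension that maps to the universal one is isomorphic to it, so $\tilde\GG=\St$.

Finally, for $g\in Q$ there is by Step 2 a push $p_i(g)$ of $\alpha_i$ that avoids the other discs and acts as $h_i(g)$. The commutator of $p_i(g)$ and $p_j(g')$ lies in $\UU_i\cap\ker\rho=1$. So $d_1$ and $d_2$ have commuting lifts in $\GG_0=\St/\<q^2\>$. Thus $1\ne\kappa\in\<q^2\>$.
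\end{proof}

By Lemma \ref{l:St}(3), the centre of $\St$ is $Z=\<K,q\>$, in which $K$ has index $2$. Put $t=q^4$.

Let $\mathbf H$ be the integral Heisenberg group with generators $u_i,u_i'$ ($1\le i\le4$) and centre generated by $z=[u_i,u_i']$. For $a\ge1$ define
$$
\Lambda_a=(\St\times\mathbf H)/\<(t^{-a},z)\>,\qquad\Lambda=\Lambda_1.
$$
The group $\Lambda_a$ has commutator subgroup $\St$ and abelianisation $\Z^8$. Replacing $u_i$ by $u_i^a$ embeds it in $\Lambda$ with index $a^4$.

\begin{prop}\label{p:Lambda}
The group $\Lambda$ is residually finite and projective. The element $t$ is central, has infinite order, and has order a power of $3$ in every finite quotient.
\end{prop}

\begin{proof}
If $J$ is a normal subgroup of finite index in $\St$, then $\Lambda/J$ is finitely generated and finite-by-abelian, hence residually finite. So everything but projectivity follows from Lemma \ref{l:St} and Proposition \ref{p:braid}.

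Embed an abelian fourfold $A$ in projective space by four times a principal polarisation, and let $A^\times$ be the affine cone minus its vertex. The variety $\Omega=(U\times A^\times)/\C^*$ is open in the join $\bar\Omega$ of $\PP(V)$ and $A$, which has dimension $n+4$. By Proposition \ref{p:braid},
$$
\Lambda=\pi_1\Omega/\<\!\<\sigma^3,T^2\>\!\>.
$$
Let $\Pi$ be a general linear subspace of codimension $n$. It misses $\PP(V)$ and $A$, and $\pi_1(\Omega\cap\Pi)=\pi_1\Omega$ by the Lefschetz theorem for smooth quasi-projective varieties \cite{GM}. We check the hypotheses of Lemma \ref{l:small} for $\Omega\cap\Pi$.

A small loop converges to a point of $\bar\Omega\cap\Pi$, so it comes from the local fundamental group of $U$ at a \emph{non-zero} section. This group is generated by half-twists supported in a union of disjoint discs. Its image in $\EU$ is finite by (a). Its image in $\St$ is centre-by-finite and is generated by elements of order $3$, so it is finite too.

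The sections with one zero of order $5$, and otherwise simple zeros, form a stratum of codimension $4$. The section $\bar\Omega\cap\Pi$ meets the corresponding stratum of $\bar\Omega$ transversally. Near a point of intersection it is the space of polynomials $w^5+a_3w^3+a_2w^2+a_1w+a_0$, with its usual discriminant. The family $w^5-s^{10}$ shows that $T^2$ is a small loop. So is $\sigma^3$.
\end{proof}

\noindent{\bf The Proof of Theorem \ref{t:genus}.}
Let $W_0$ be a surface with fundamental group $\Lambda$, and let $W_j$ be the cover corresponding to $\Lambda_a$ with $a=2^j$.

The centraliser of $\St=[\Lambda_a,\Lambda_a]$ in $\Lambda_a$ is $Z\mathbf H$, whose commutator subgroup is $\<t^a\>$. So the index $[Z:\<t^a\>]=a[Z:\<t\>]$ is an invariant of $\Lambda_a$, and the groups $\Lambda_a$ are pairwise non-isomorphic.

On the other hand, $\hat\Lambda_a$ is the quotient of $\widehat\St\times\hat{\mathbf H}$ by the closure of $\<(t^{-a},z)\>$. Choose $\nu\in\hat\Z^\times$ with $3$-adic component $a^{-1}$. There is an automorphism of $\hat{\mathbf H}$ with $u_i\mapsto u_i^\nu$, $u_i'\mapsto u_i'$ and $z\mapsto z^\nu$. Since the closure of $\<t\>$ is a pro-$3$ group, $(t^{-1},z^\nu)$ and $(t^{-a},z)$ generate the same closed subgroup. Hence $\hat\Lambda\cong\hat\Lambda_a$.\hfill$\square$

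\section{The proof of Theorem \ref{t:pair}}

We now apply Section \ref{s:push} with $Q=\Lambda$ and $R=k\Lambda$.

\begin{prop}\label{p:Gamma}
There is a residually finite projective group of the form
$$
\G=\HH\rtimes(\pm\Lambda\times\Delta).
$$
Here $\HH$ is the Heisenberg group of a free non-singular $R$-module $M$ of rank at least $2$, the group $\pm\Lambda$ acts through $h$, and $\Delta$ is a cocompact Fuchsian group acting through $\U(M)$.
\end{prop}

\begin{proof}
Every group of this form is residually finite. Indeed, let $I$ be the kernel of the map from $R$ to the group algebra of a finite quotient of $\Lambda$. The $E(v,b)$ with $v\in IM$ and $b\in I$ form an invariant normal subgroup of finite index in $\HH$, and these subgroups intersect trivially.

\smallskip
\emph{The family.} Let $W$ be a smooth projective surface with $\pi_1W=\Lambda$. Take a Lefschetz pencil on $W$ with irreducible members, and let $w_0$ be one of its base points. For a smooth member $C$, the map $\lambda:\pi_1(C,w_0)\to\Lambda$ is onto, and the vanishing cycles normally generate its kernel.

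Let $\TT_0$ parametrise the smooth members together with an ordered set $B$ of eight distinct points other than $w_0$. It has the compactification $\PP^1\times_{\overline{\mathcal M}_{g,1}}\overline{\mathcal M}_{g,9}$, which carries a family of stable pointed curves. Consider the boundary divisors where two or three points of $B$ collide, and those that lie over the singular members. Let $\mathcal V$ consist of the vanishing cycles of all paths to general points of these divisors, together with the meridians of $B$. Sliding a curve over a point of $B$ changes the value of $\e$ on it. So $\mathcal V$ satisfies the hypotheses of Proposition \ref{p:heis}, for any choice of $\e$.

Fix $\e$, and let $\TT\to\TT_0$ be the finite cover corresponding to its stabiliser. Take a smooth projective compactification of $\TT$ that maps to that of $\TT_0$, and in it a general complete intersection curve $\bar\Sigma$. Put $\Sigma=\bar\Sigma\cap\TT$. Then $\pi_1\Sigma\to\pi_1\TT$ is onto, and $\bar\Sigma$ meets every boundary divisor at general points. So each member of $\mathcal V$, other than the meridians, is a vanishing cycle of the stable family over $\bar\Sigma$.

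Let $\Delta$ be the quotient of $\pi_1\Sigma$ by the sixth powers of the loops around the punctures. After removing further points from $\Sigma$ if necessary, $\Delta$ is a cocompact Fuchsian group. Let $\mathcal X\to\Sigma$ be the family of punctured curves $C\smallsetminus B$. The section $w_0$ gives
$$
\pi_1\mathcal X=\pi_1(C\smallsetminus B)\rtimes\pi_1\Sigma.
$$

\emph{The group.} Trivialise the tangent line at $w_0$ over $\Sigma$, and place the disc $D_\alpha$ at $w_0$. Then $\pi_1\Sigma$ acts by mapping classes that fix $D_\alpha$ and preserve $\e$ and $\lambda$. Their lifts that fix the preimage of $D_\alpha$ define a homomorphism $\mu$ from $\pi_1\Sigma$ to the stabiliser $\HH\rtimes\U(M)$ of $e$ in $\U(M^+)$. Pushing is natural, so $\psi$ is equivariant when $\pi_1\Sigma$ acts on $G$ by conjugation through $\mu$.

The monodromy around a puncture is a product of powers of twists in disjoint curves on which $\lambda$ is trivial. By (c), therefore, $\mu$ factors through $\Delta$. Put $\G=\tilde G\rtimes_\mu\Delta$. Multiplying each $d\in\Delta$ by the inverse of the $\HH$-component of $\mu(d)$, we see that $\G$ has the stated form. The map $\psi$ extends to an epimorphism
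$$
\rho:\pi_1\mathcal X\to G\rtimes\Delta=\G/\<\tau\>.
$$
The target is residually finite, as $\<\tau\>$ is finite. By Lemma \ref{l:serre} it suffices to show that $\rho$ satisfies the hypotheses of Lemma \ref{l:small}.

\smallskip
\emph{Small loops.} A small loop in $\mathcal X$ is null-homotopic in $W$ and has finite order in $\Delta$. The kernel of $G\rtimes\Delta\to\Lambda\times\Delta$ is a torsion group, so the image of the loop under $\rho$ has finite order.

By Proposition \ref{p:heis}, $\ker\rho$ is normally generated by the sixth powers of the puncture loops in the section $w_0$, the squares of the meridians of $B$, and the elements $\delta^{o(\delta)}$ with $\delta$ a vanishing cycle. The first two kinds are small loops.

For the third kind, choose coordinates near the node in which the family is $\xi\zeta=s^j$. For $m\geq 1$ and $0\le a\le jm$, the map $u\mapsto(\xi,\zeta,s)=(u^a,u^{jm-a},u^m)$ gives a small loop $\ell_a$. In the local fundamental group, which is abelian, $\ell_a=\delta^{\pm a}\ell_0$. Now $\ell_0$ is the $m$-th power of a fixed small loop, so we can choose $m\ge3$ with $\rho(\ell_0)=1$. Then $\ell_0$ and $\ell_{o(\delta)}$ are small loops in $\ker\rho$, and the subgroup they generate contains $\delta^{o(\delta)}$.
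\end{proof}

\noindent{\bf The Proof of Theorem \ref{t:pair}(1).}
The ring $R$ is free over its central subring $k[t^{\pm1}]$. So $c=1+t$ is neither a zero-divisor nor a unit. The formula
$$
\phi(E(v,b))=E(cv,c\bar cb)
$$
defines an injective, non-surjective endomorphism of $\HH$. It commutes with the action of $\pm\Lambda\times\Delta$, so we can extend it to $\G$ by the identity on that subgroup.

Consider a finite quotient of $\G$, and let $\bar\HH$ be the image of $\HH$. Then $\bar\HH^{ab}$ is an $R$-module quotient of $M$. By Proposition \ref{p:Lambda}, $t^m$ acts trivially on it for some odd $m$. As
$$
(1+t)(1-t+\dots+t^{m-1})=1+t^m,
$$
and $2$ is invertible in $k$, the element $c$ acts invertibly on $\bar\HH^{ab}$. So $\phi(\HH)$ maps onto $\bar\HH^{ab}$, and hence onto the nilpotent group $\bar\HH$.

Thus $\hat\phi:\hat\G\to\hat\G$ is surjective. Finitely generated profinite groups are Hopfian, so $\hat\phi$ is an automorphism.\hfill$\square$

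\medskip
To make the two groups of the pair different, we need to know that $\phi$ moves $\tau$ in a way that no automorphism can. Let $\mathcal O$ be the ring of central elements $b\in R$ with $b=\bar b$.

\begin{lemma}\label{l:orbit}
The group $\mathcal O^\times$ is finite, and every automorphism of $\G$ sends $\tau$ to $E(0,u)$ for some $u\in\mathcal O^\times$.
\end{lemma}

\begin{proof}
An element of $\Lambda$ with finitely many conjugates centralises a subgroup of finite index in $\mathbf H$, so it lies in $\St$. By Lemma \ref{l:St}(3) it then lies in $Z$. Thus the centre of $R$ is $kZ$. As $Z$ is $\Z$ or $\Z\times\Z/2$, this ring is a product of at most two Laurent polynomial rings, and only finitely many of its units are fixed by the involution.

An irreducible linear group in characteristic $3$ has no non-trivial normal $3$-subgroup. It follows that $\pm\Lambda\times\Delta$ has none, and so $\HH$ is characteristic in $\G$.

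Let $\mathcal O'$ be the set of $\G$-equivariant endomorphisms $f$ of $M=\HH^{ab}$ such that $[v,w]=1$ implies $[fv,w]=1$. It contains $\mathcal O$, by \eqref{e:comm}. Conversely, let $f\in\mathcal O'$ and suppose that $\<v,w\>=0$. Then $[rv,w]=1$ for all $r\in R$, so $a=\<fv,w\>$ satisfies $ra+\overline{ra}=0$ for all $r$. Taking $r=1$ and $r=t$ gives $(t-t^{-1})a=0$, so $a=0$.

Hence $fv\in Rv$ whenever $v$ belongs to a basis of $M$. Applying this to a basis $(v_i)$ and to the vectors $v_i+rv_j$, we find that $f$ is multiplication by a central element $u$. A pair with $\<v,w\>=t-t^{-1}$ shows that $u=\bar u$. Thus $\mathcal O'=\mathcal O$.

This describes $\mathcal O$, and its action $u\cdot[v,w]=[uv,w]$ on $[\HH,\HH]$, in terms of $\G$ alone. The elements of $[\HH,\HH]$ that are central in $\G$ form the free $\mathcal O$-module generated by $\tau$. An automorphism of $\G$ acts semilinearly on this module, so it sends $\tau$ to a generator.
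\end{proof}

\noindent{\bf The Proof of Theorem \ref{t:pair}(2).}
The element $\phi(\tau)=E(0,c\bar c)$ is central of order $3$, and $c\bar c$ is not a unit. Since $\G/\<\phi(\tau)\>$ is residually finite, there is a finite quotient $\chi:\G\to\Phi$ that kills $\phi(\tau)$ but none of the finitely many $E(0,u)$ with $u\in\mathcal O^\times$.

Choose a prime $p$ such that $\G$ has no $p$-torsion. This is possible because the kernel of the reduction of $\EU$ modulo the augmentation ideal has finite index and is residually a $3$-group. Let $F$ be the additive group of $\mathbb F_p\Phi$, and put
$$
P=F\rtimes_{\chi\phi}\G,\qquad P'=F\rtimes_\chi\G.
$$
Both groups are residually finite, so both are projective by Lemma \ref{l:serre}. The embedding $u=({\rm id},\phi):P\hookrightarrow P'$ induces an isomorphism of profinite completions because $\phi$ does.

In each of these groups, $F$ is the set of elements of order dividing $p$. An isomorphism $P\to P'$ would therefore induce an automorphism of $\G$ taking $\ker\chi\phi$ to $\ker\chi$. But $\tau\in\ker\chi\phi$, and by Lemma \ref{l:orbit} no automorphism sends $\tau$ into $\ker\chi$. So $P\not\cong P'$.\hfill$\square$

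\end{document}
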